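\documentclass{article}
\usepackage[a4paper,left=3.3cm,right=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Lop}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}

\title{Fourier Integrability Thresholds\\ of Rational Self-Similar Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical exponent for the $L^r$ integrability of the Fourier
transform of a self-similar measure with integer digits and rational contraction
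ratio $\lambda=p/q$, where $p\geq2$. This class contains all biased and unbiased
Bernoulli convolutions with such a ratio. We show that the critical exponent is
the unique $r$ at which the spectral radius of an explicit positive operator
equals $\lambda$, and we compute the exact power of divergence of the integral
at every smaller exponent. The analysis rests on a closed formula for the
worst-case growth rate of weighted expansions of integers in base $q/p$.
For the unbiased Bernoulli convolution we deduce that the transition to an
absolutely convergent Fourier integral takes place at $\lambda=2/\pi$, up to an
error smaller than $q^{-2}$.
\end{abstract}

\section{Introduction}
This paper is concerned with the size of the Fourier transform of the law $\nu$
of a random series
\begin{equation}\label{eq:series}
 \sum_{j\geq0}\lambda^jD_j,\qquad \lambda=\frac pq,\qquad 2\leq p<q,\qquad \gcd(p,q)=1,
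\end{equation}
where the digits $D_j$ are independent, identically distributed, non-constant,
and take finitely many integer values. After an affine change of variable, we
assume that the differences of these values generate $\Z$. Then
\[
 \widehat\nu(\xi)=\prod_{j\geq0}\chi(\lambda^j\xi),\qquad \chi(t)=\E\,e^{-2\pi itD_0},
\]
and $|\chi|<1$ outside $\Z$. Digits in $\{0,1\}$ give the Bernoulli
convolutions. We ask for which $r>0$ one has $\widehat\nu\in L^r(\R)$. The case
$r=2$ is the existence of a square-integrable density, the case $r=1$ yields a
continuous density, and larger exponents govern the convolution powers of $\nu$.

The regularity of Bernoulli convolutions is a classical subject, going back to
Erd\H{o}s \cite{Er}. For typical ratios, densities were obtained by Solomyak
\cite{So} and Shmerkin \cite{Sh}. For a prescribed rational ratio, the theorems
of Hochman \cite{Ho} and Shmerkin \cite{Sh} give the dimension and the $L^s$
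dimensions. Varj\'u \cite{Va} proved absolute continuity, and Kittle and Kogler
\cite{KK} continuity of the density, for ratios very close to one. Very
recently, Cheng, Fang, Ma and Zhang \cite{CFMZ} decided, for every rational
$\lambda>1/2$, every bias and every finite $s$, whether there is a density in
$L^s$. They treat algebraic ratios in \cite{CFMZ2}.

On the Fourier side much less is known. For Bernoulli convolutions, the results
of \cite{CFMZ} settle $r=2$ by Plancherel's theorem. Separating even and odd
digits, they also give $\widehat\nu\in L^1$ in the unbiased case when
$\lambda>2^{-1/2}$. However, the integrability of $\widehat\nu$ cannot be read
off from that of the density: in \cite[Example 2.3]{CFMZ} the density lies in
$L^{5/2}$ while $\widehat\nu\notin L^{5/3}$. Unless $r$ is an even integer,
$|\widehat\nu|^r$ is in general not the transform of a positive measure, and the
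dimension theory of self-similar measures on the line does not apply to it. For
a model with random contraction ratios, Baker, Koivusalo, Troscheit and Zhang
\cite{BKTZ} obtained almost sure integrability above the value $2/\pi$.

Our main contribution is to locate the threshold for every measure of the form
\eqref{eq:series}. Let $\rho(r)$ be the spectral radius of the positive operator
\[
 g\longmapsto\frac1q\sum_{-q/2<a\leq q/2}\big|\chi(\lambda x+a/q)\big|^r\,g(\lambda x+a/q).
\]
We prove in Theorem \ref{thm:main} that $\widehat\nu\in L^r$ if
$\rho(r)<\lambda$, and that $\int_{-T}^T|\widehat\nu|^r$ grows like an explicit
positive power of $T$ if $\rho(r)>\lambda$. This decides every exponent except
the single one with $\rho(r)=\lambda$, which we do not treat.

Several ideas come from earlier work. The tree of integers on which we work is
that of the rational base number systems of \cite{AFS}. Our entropy argument on
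this tree is a $p$-adic counterpart of those of Hochman \cite{Ho} and of Jordan
and Rapaport \cite{JR}, and it uses a form of the projection entropy of Feng and
Hu \cite{FH}. To pass from subexponential growth to convergence we follow the
scheme used for $r=2$ in \cite{CFMZ}: count the steps at which a rounded
geometric progression breaks its recurrence, control them by the Subspace
Theorem, and replace the length by the number of breaks through an entropy
estimate. Sums of shifted copies also appear in that paper. We prove all of
these steps in the form that we need.

\subsubsection*{Structure of the paper and main contributions}
Section \ref{sec:prelim} fixes the notation and states the main theorem. The
results quoted from the literature are collected in Appendix \ref{app}.
\begin{itemize}
\item Section \ref{sec:growth} computes the worst-case growth rate of weighted
paths in base $q/p$, for arbitrary nonnegative weights (Theorem
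\ref{thm:growth}).
\item Section \ref{sec:conv} proves convergence of the integral when the
spectral radius is smaller than $\lambda$ (Theorem \ref{thm:conv}).
\item Section \ref{sec:div} proves the matching lower bound, allowing for zeros
of $\chi$ (Theorem \ref{thm:div}).
\item Section \ref{sec:bern} specializes to unbiased Bernoulli convolutions and
identifies the threshold $2/\pi$ (Corollary \ref{cor:bern}).
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
We write $\theta=q/p$, we denote by $\|x\|$ the distance from $x$ to $\Z$, and we
use $H$ and $I$ for Shannon entropy and mutual information. The constants
$c,C>0$ may change from line to line.

\begin{definition}[Paths]
Let $A$ be a complete residue system modulo $q$. Unless otherwise stated,
$A=\Z\cap(-q/2,q/2]$. A path of length $n$ is a sequence of integers
$K_0,\dots,K_n$ whose digits $a_j=pK_{j+1}-qK_j$ belong to $A$. We call $K_n$ a
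descendant of $K_0$ of order $n$, and $K_0$ the ancestor of $K_n$.
\end{definition}

Since $a_j\equiv pK_{j+1}\pmod q$, every integer ends exactly one path of length
$n$. For any sequence of integers, whether or not its digits lie in $A$, we have
\begin{gather}
 p^nK_n=q^nK_0+\sum_{j<n}a_jp^jq^{n-1-j},\label{eq:sum}\\
 \lambda^{n-j}K_n=K_j+e_j,\qquad e_j=e_j(a):=\frac1q\sum_{j\leq i<n}a_i\lambda^{i-j}.\label{eq:err}
\end{gather}
A word $a\in\Z^n$ can be read from $K_0$ if and only if the right side of
\eqref{eq:sum} is divisible by $p^n$. This singles out one class of $K_0$ modulo
$p^n$. Moreover, the sums in \eqref{eq:sum} are distinct modulo $q^n$ for
distinct words in $A^n$, as one sees from the last index at which the words
differ. Thus words in $A^n$ correspond bijectively to classes of $K_n$ modulo
$q^n$, and blocks of $n$ digits can be regarded as single digits for the pair
$(p^n,q^n)$.

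\begin{definition}[Weights and spectral radius]
A weight is a continuous $1$-periodic function $\varphi:\R\to[0,1]$ with
$\varphi(0)=1$. It is regular if it is positive and Lipschitz. We set
\[
 W_n^\varphi(\xi)=\prod_{j=1}^n\varphi(\lambda^j\xi),\qquad
 W^\varphi=\lim_nW_n^\varphi,\qquad
 \varphi_n(t)=\prod_{j<n}\varphi(p^jq^{n-1-j}t).
\]
On the continuous functions on $\{|x|\leq\frac1{2(1-\lambda)}\}$ we consider
\[
 \Lop_\varphi g(x)=\frac1q\sum_{a\in A}\varphi(\lambda x+a/q)\,g(\lambda x+a/q),
 \qquad \rho(\varphi)=\inf_n\|\Lop_\varphi^n1\|_\infty^{1/n}.
\]
\end{definition}

By positivity, the infimum is a limit and equals the spectral radius of
$\Lop_\varphi$. The function $\rho$ is monotone and upper semicontinuous, so that
\begin{equation}\label{eq:usc}
 \rho(\psi)\to\rho(\varphi)\qquad\text{if $\psi\geq\varphi$ and $\psi\to\varphi$ uniformly.}
\end{equation}
From \eqref{eq:err} we obtain
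\begin{equation}\label{eq:iterate}
 \Lop_\varphi^n1(x)=q^{-n}\sum_{N\bmod q^n}W_n^\varphi(N+x).
\end{equation}
The right side has period one and mean $\int_0^1\varphi_n$. A regular weight
$\psi$ has bounded distortion, that is,
$W_n^\psi(\xi)\leq e^{C|\xi-\xi'|}W_n^\psi(\xi')$ uniformly in $n$. Hence
\begin{equation}\label{eq:regular}
 \rho(\psi)=\lim_n\Big(q^{-n}\sum_{N\bmod q^n}W^\psi_n(N)\Big)^{1/n}
 =\lim_n\Big(\int_0^1\psi_n\Big)^{1/n}.
\end{equation}

Now put $\rho(r)=\rho(|\chi|^r)$. This function is non-increasing, and it is
log-convex by \eqref{eq:iterate} and H\"older's inequality. Jensen's inequality
gives $\rho(r)\geq\exp(r\int_0^1\log|\chi|)$, which tends to $1$ as $r\to0$. On
the other hand, $\rho(r)\leq\|\Lop_{|\chi|^r}1\|_\infty\to1/q<\lambda$ as
$r\to\infty$. Therefore there is exactly one $r_*\in(0,\infty)$ with
$\rho(r_*)=\lambda$.

\begin{theorem}\label{thm:main}
Let $\nu$ be the law of \eqref{eq:series}. If $r>r_*$, then
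$\widehat\nu\in L^r(\R)$. If $0<r<r_*$, then $\widehat\nu\notin L^r(\R)$, and
more precisely
\[
 \lim_{T\to\infty}\frac{1}{\log T}\log\int_{-T}^T|\widehat\nu(\xi)|^r\,d\xi
 =1-\frac{\log\rho(r)}{\log\lambda}>0 .
\]
\end{theorem}

Since $|\widehat\nu(\lambda\xi)|^r=W^{\varphi}(\xi)$ for $\varphi=|\chi|^r$, this
follows from Theorems \ref{thm:conv} and \ref{thm:div} below.

\begin{remark}\label{rem:reduce}
Replace $(p,q,\varphi)$ by $(p^\ell,q^\ell,\varphi_\ell)$. This changes
$W^\varphi$ only by a dilation of the variable, and it replaces $\rho$ by
$\rho^\ell$, by \eqref{eq:regular} and \eqref{eq:usc}. It preserves the property
$\varphi<1$ outside $\Z$, and also that of being a power of the modulus of a
trigonometric polynomial. Hence in Sections \ref{sec:conv} and \ref{sec:div} we
may and do assume $\lambda\leq1/10$.
\end{remark}

\section{Growth rate of weighted paths}\label{sec:growth}
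In this section we study the total weight of the paths issuing from the worst
starting point. For a complete residue system $A$ and $w:A\to[0,\infty)$, let
$S_n(K)$ be the sum of $\prod_{j<n}w(a_j)$ over the paths of length $n$ from $K$.
There are two obvious lower bounds for $\sup_KS_n(K)$. Every word can be read
from some $K$, and the average of $S_n(K)$ over $K$ modulo $p^n$ is
$(\sum_aw(a)/p)^n$. We show that one of the two is always sharp.

\begin{theorem}\label{thm:growth}
For every complete residue system $A$ and every $w:A\to[0,\infty)$,
\[
 \lim_n\Big(\sup_{K\in\Z}S_n(K)\Big)^{1/n}
 =\max\Big\{\max_{a\in A}w(a),\ \frac1p\sum_{a\in A}w(a)\Big\}.
\]
\end{theorem}

The proof uses invariant measures. Let $\mu$ be a probability on $A^\Z$ that is
invariant under the shift $\sigma$, and let $h_\mu$ be its entropy. In the ring
$\varprojlim\Z/p^n\Z$, where $p$ need not be prime, define
\[
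 X_j=-\frac1q\sum_{i\geq0}a_{j+i}\lambda^i,\qquad\text{so that}\qquad pX_{j+1}=qX_j+a_j .
\]
Then $X_0\bmod p^n$ is the class from which $a_0,\dots,a_{n-1}$ can be read. Put
\[
 F_n=H(a_0,\dots,a_{n-1}\mid X_0\bmod p^n)=H(a_0,\dots,a_{n-1})-H(X_0\bmod p^n).
\]
Call a divisor $d$ of $p$ unitary if $\gcd(d,p/d)=1$. Given $a_0,\dots,a_{t-1}$,
the difference $X_0-\lambda^tX_t$ is constant. Hence, for unitary $d$, these
digits fix $X_0\bmod d^t$, and given them the residues $X_0\bmod d^{t+m}$ and
$X_t\bmod d^m$ determine each other. In particular $F_n$ is subadditive, and we
can define
\[
 h(\mu)=\lim_nF_n/n=\inf_nF_n/n .
\]

\begin{lemma}\label{lem:uniform}
Let $\mu$ be ergodic and $d$ a unitary divisor of $p$. Let $g_m^d$ be the entropy
of the conditional law of $X_0\bmod d^m$ given $(a_j)_{j<0}$, regarded as a
random variable. Then $g_m^d/m$ converges in $L^1$ to a constant
$\alpha_d\leq\log d$, and $H(X_0\bmod d^m)/m\to\alpha_d$.
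\end{lemma}
\begin{proof}
Write $g_m=g_m^d$, and let $\E^-$ denote expectation given $(a_j)_{j<0}$. By the
chain rule and the observation above,
$g_{m+m'}\geq g_m+\E^-[g_{m'}\circ\sigma^m]$. Thus $\E g_m/m$ has a limit
$\alpha_d$. Iterating and averaging over the $m$ possible offsets gives
\[
 g_n\geq\frac1m\,\E^-\sum_{i=0}^{n-m}g_m\circ\sigma^i .
\]
By the ergodic theorem in $L^1$, we get $\E(\E g_m/m-g_n/n)^+\to0$ for each $m$.
Hence $\E(\alpha_d-g_n/n)^+\to0$. Together with the convergence of the means,
this gives convergence in $L^1$. Finally,
\[
 0\leq H(X_0\bmod d^m)-\E g_m\leq I\big(a_0,\dots,a_{m-1};(a_j)_{j<0}\big)
 =H(a_0,\dots,a_{m-1})-mh_\mu,
\]
which is $o(m)$.
\end{proof}

Next we prove that any positive amount of branching forces full $p$-adic
dimension.

\begin{proposition}\label{prop:dichotomy}
If $\mu$ is ergodic and $h(\mu)>0$, then $h(\mu)=h_\mu-\log p$.
\end{proposition}
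\begin{proof}
Since $h(\mu)=h_\mu-\alpha_p$, it suffices to prove $\alpha_d=\log d$ for all
unitary divisors $d$. We use induction on $d$, the case $d=1$ being trivial. Fix
$d>1$ and $m\geq1$. The symbol $o(\cdot)$ will refer to $\ell\to\infty$.

Let $B=(a_0,\dots,a_{\ell-1})$. Write $X_0=\kappa+p^\ell X'$ with
$\kappa\in\{0,\dots,p^\ell-1\}$, so that $\kappa$ is a function of $B$. Then
\[
 V:=X_\ell=U+Y,\qquad U=q^\ell X',\qquad
 Y=p^{-\ell}\Big(q^\ell\kappa+\sum_{j<\ell}a_jp^jq^{\ell-1-j}\Big).
\]
The integer $Y$ is a function of $B$, it satisfies $|Y|\leq Cq^\ell$, and
$(\kappa,Y)$ determines $B$. Choose $L=C_1\ell$, with $C_1$ independent of $\ell$
and $m$, so that $Y\bmod d^L$ determines $Y$. Put $n=L+m$. We claim that
\begin{equation}\label{eq:indep}
 I(B;U\bmod d^n\mid\kappa)=o(\ell),\qquad I(B;V\bmod d^n\mid\kappa)=o(\ell).
\end{equation}
Indeed, the chain rule gives $F_{\ell+n}\leq H(B\mid X_0\bmod p^{\ell+n})+F_n$, so
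the first quantity is at most $F_\ell+F_n-F_{\ell+n}=o(\ell)$. The second is at
most $I(B;a_\ell,\dots,a_{\ell+n-1})=o(\ell)$.

For $0\leq t<L$, let $\mathcal G_t$ be the partition generated by $\kappa$,
$Y\bmod d^t$ and $U\bmod d^t$. Replacing $U$ by $V$ gives the same partition.
Let $Y^t,U^t,V^t\in\Z/d^m\Z$ be the numbers formed by the base-$d$ digits of
$Y,U,V$ in positions $t,\dots,t+m-1$. On each atom of $\mathcal G_t$, the carry
$V^t-U^t-Y^t$ is constant. Each digit occurs in at most $m$ of these windows.
Hence the chain rule, \eqref{eq:indep} and Lemma \ref{lem:uniform} give
\begin{align}
 \sum_{t<L}\big(I(Y^t;U^t\mid\mathcal G_t)+I(Y^t;V^t\mid\mathcal G_t)\big)&=o(\ell),\label{eq:a}\\
 \sum_{t<L}H(Y^t\bmod d\mid\mathcal G_t)\geq H(B\mid\kappa,\,U\bmod d^n)&\geq h(\mu)\ell-o(\ell),\label{eq:b}\\
 \sum_{t<L}H(V^t\mid\mathcal G_t)\leq mH(V\bmod d^n)&=m\alpha_dL+o(\ell).\label{eq:c}
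\end{align}

Choose $t$ uniformly and then an atom $G$ of $\mathcal G_t$ according to $\mu$,
and write $H_G$ for entropy conditional on $G$. By \eqref{eq:a} and \eqref{eq:b},
there is $\delta>0$, independent of $m$, such that for large $\ell$ the following
holds with probability at least $\delta$: we have $H_G(Y^t\bmod d)\geq\delta$, and
both mutual informations in \eqref{eq:a} are $o(1)$ on $G$. Call such atoms good.

On a good atom, $Y^t$ takes two values $y\not\equiv y'\pmod d$, each with
probability bounded below independently of $\ell$. By Pinsker's inequality, the
law of $V^t$ is within $o(1)$ of that of $U^t+y$ plus the carry, and likewise for
$y'$. So it is within $o(1)$ of a law invariant under the subgroup generated by
$y-y'$. There is a maximal prime power $s$ dividing $d$ such that
$s\nmid y-y'$. By the Chinese remainder theorem, our subgroup contains a subgroup
of order at least $s^{m-1}$ that is trivial modulo $(d/s)^m$. Consequently
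\begin{equation}\label{eq:gain}
 H_G(V^t)\geq H_G\big(V^t\bmod(d/s)^m\big)+(m-1)\log s-o(1).
\end{equation}

Every atom of $\mathcal G_t$ is determined by $(a_j)_{j<\ell+t}$. Given these
digits, $V^t$ is an affine function of $X_{\ell+t}\bmod d^m$ with the invertible
multiplier $(p/d)^tq^{-t}$. By concavity, for every atom $G$ and every unitary
divisor $d'$ of $d$,
\[
 H_G\big(V^t\bmod (d')^m\big)\geq\E\big[g_m^{d'}\circ\sigma^{\ell+t}\,\big|\,G\big].
\]
We use this with $d'=d/s$ in \eqref{eq:gain}, where $\alpha_{d/s}=\log(d/s)$ by
induction, and with $d'=d$ on the atoms that are not good. Averaging and
comparing with \eqref{eq:c}, we find as $\ell\to\infty$
\[
 \delta\,(\log d-\alpha_d)\leq\frac{\log d}m+\sum_{d'}\E\big|g_m^{d'}/m-\alpha_{d'}\big| .
\]
The right side tends to zero as $m\to\infty$, by Lemma \ref{lem:uniform}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
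The limit exists by submultiplicativity. Only the upper bound remains, and for
this we may assume $w>0$. For each $n$, take $K$ maximizing $S_n(K)$, and choose
a path from $K$ at random with probability proportional to its weight. Then
\[
 \log S_n(K)=H(a_0,\dots,a_{n-1})+\E\sum_{j<n}\log w(a_j).
\]
Along a subsequence, the averages over $j$ of the laws of
$(a_j,\dots,a_{j+\ell-1})$ converge, for all $\ell$, to the marginals of an
invariant measure $\mu$. The digits before position $j$ determine
$K_j\bmod p^\ell$. Splitting the word into blocks and averaging over the offsets,
we get
\[
 H(a_0,\dots,a_{n-1})\leq\frac1\ell\sum_{j\leq n-\ell}
 H(a_j,\dots,a_{j+\ell-1}\mid K_j\bmod p^\ell)+2\ell\log q .
\]
Conditional entropy is concave in the joint law. Hence the logarithm of the
growth rate is at most $h(\mu)+\int\log w(a_0)\,d\mu$.

This functional is upper semicontinuous, because $h$ is an infimum of continuous
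functions. It is affine, because $F_n$ is affine up to an error of at most
$\log2$. By Bauer's maximum principle we may therefore take $\mu$ ergodic. If
$h(\mu)=0$, the value is at most $\log\max w$. Otherwise, by Proposition
\ref{prop:dichotomy} and \eqref{eq:gibbs}, it is at most
\[
 H(a_0)+\int\log w(a_0)\,d\mu-\log p\leq\log\Big(\frac1p\sum_aw(a)\Big).\qedhere
\]
\end{proof}

We return to the default digit set. For a regular weight $\psi$, let
$Z_n^\psi$ be the supremum over $K$ of the sum of $W_n^\psi(N)$ over the
descendants $N$ of $K$ of order $n$.

\begin{corollary}\label{cor:growth}
For every regular weight,
$\limsup_n(Z_n^\psi)^{1/n}\leq\max\{1,\theta\rho(\psi)\}$.
\end{corollary}
\begin{proof}
By \eqref{eq:err} and bounded distortion,
$W^\psi_{i\ell}(K_{i\ell})\leq\prod_{b=1}^iC\,W^\psi_\ell(K_{b\ell})$, with $C$
independent of $\ell$. Each factor depends only on the corresponding block of
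digits. Theorem \ref{thm:growth} for $(p^\ell,q^\ell)$ bounds the $\ell$-th power
of the growth rate by
$C\max\{1,\,p^{-\ell}\sum_{N\bmod q^\ell}W^\psi_\ell(N)\}$. Now let
$\ell\to\infty$ and use \eqref{eq:regular}.
\end{proof}

\section{The integrable setting}\label{sec:conv}
When $\rho<\lambda$, Corollary \ref{cor:growth} gives subexponential growth. The
aim of this section is to upgrade it to convergence.

\begin{theorem}\label{thm:conv}
Let $\varphi$ be a weight with $\varphi<1$ outside $\Z$. If
$\rho(\varphi)<\lambda$, then $\int_\R W^\varphi<\infty$.
\end{theorem}

Recall that $\lambda\leq1/10$. The predecessor of a nonzero integer is then
smaller in modulus, so each $N\neq0$ ends a unique path $0=K_0,\dots,K_n=N$ with
$a_0\neq0$. Let $k(N)$ be the number of its nonzero digits. The \emph{depth} of a
position $0\leq j<n$ is
\[
 d_j=\max\{d\leq n-j:\ p^d\mid K_j\}.
\]
Thus $d_0=n$, and the depth drops by exactly one across a zero digit. We first
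show that few nonzero digits can occur at a large depth.

\begin{lemma}\label{lem:depth}
For every $\delta>0$ there is $R$ such that, for all $N\neq0$,
\[
 \sum_{j:\ a_j\neq0,\ d_j\geq R}\log d_j\leq\delta\,k(N).
\]
\end{lemma}
\begin{proof}
In this proof $C_0$, $M$, $s$, $s_0$ and $b$ are powers of two. Fix $C_0$ with
$2^{C_0/2}\geq2q^2$. Let $E=\{j:a_j\neq0\}$ and
$E_s=\{t\in E:d_t\geq C_0s\}$. We will use that a sum
$\sum_{j<g}a'_jp^jq^{g-1-j}$ with digits in $A$, not all zero, is a nonzero
integer of modulus at most $q^g$.

First, distinct points of $E_s$ are at distance at least $s$. Otherwise
\eqref{eq:sum}, applied between them, would give such a sum with $g<s$ that is
divisible by $p^{C_0s}>q^s$.

Second, for each $M$ there is $s_0\geq M$ with the following property: if
$s\geq s_0$ and $t\in E_s$, then $E\cap[t,t+C_0s)$ cannot be covered by $M$
disjoint intervals of $s/M$ integers. Suppose it can. Put $g=C_0s$, and split
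\[
 \sum_{j<g}a_{t+j}p^jq^{g-1-j}=x_1+\dots+x_i,\qquad i\leq M,
\]
according to the intervals that contain a nonzero digit, with $x_1$ containing
the term $j=0$. No subsum vanishes, we have $|x_j|\leq q^g$, and the total is
divisible by $p^g$. The part of each $x_j$ coprime to $pq$ is at most $q^{s/M}$.
For a prime $\varpi\mid p$ we also have $|x_1|_\varpi\geq q^{-s}$. Theorem
\ref{thm:evertse}, with $q^\varepsilon=\sqrt2$, gives
$2^{-g}q^s\geq c\,q^{-s}2^{-g/2}$. This is false for large $s$.

Now let $\mathcal N(b)$ be the number of intervals $[ib,(i+1)b)$, $i\in\Z$, that
meet $E$. For $s\geq s_0$ and $t\in E_s$, one of the at most two such intervals of
length $C_0s$ meeting $[t,t+C_0s)$ contains more than $M/2$ occupied intervals of
length $s/M$. By the separation, each long interval arises in this way from at
most $2C_0$ points $t$. Hence
\[
 \mathcal N(s/M)-\mathcal N(C_0s)\geq\frac{M}{4C_0}\,|E_s| .
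\]
Since $\mathcal N\leq k(N)$, summing over $s$ and telescoping gives
\[
 \sum_{s\geq s_0}|E_s|\leq\frac{4C_0\log_2(C_0M)}M\,k(N).
\]
A point $t\in E$ with $d_t\geq R:=(C_0s_0)^2$ is counted at least
$\frac12\log_2d_t$ times on the left. It remains to choose $M$ large.
\end{proof}

Fix $R$, and consider integers whose path has length $n\geq R$. The
\emph{record} of $N$ consists of $k(N)$ and of all triples $(i,d_j,a_j)$ such
that $a_j$ is the $i$-th nonzero digit and $d_j\geq R$. It determines $n=d_0$.
Call a position $j$ \emph{active} if $d_j<R$ or $a_j\neq0$.

If $d_j\geq R$, then $a_j$ is determined by the record and the previous digits,
because the depth is strictly decreasing along a run of zeros. So the record and
the previous digits always determine whether $j$ is active. If $d_j<R$, then a
nonzero digit or the end of the path occurs within $R$ steps. So there are at
most $3Rk(N)$ active positions.

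\begin{proposition}\label{prop:amplify}
Let $\psi$ be a regular weight with $\rho(\psi)\leq\lambda$. For all $R$ and
$\delta>0$ there is $C'$ such that every set $\mathcal F$ of integers with a
common record, having $k$ nonzero digits, satisfies
$\sum_{N\in\mathcal F}W^\psi(N)\leq C'e^{\delta k}$.
\end{proposition}
\begin{proof}
Denote the sum by $\Sigma$, let $n$ be the common length, and put
$\omega=3Rk/n$. We will choose a small $\beta>0$ and then a large $L$. The
constants $C$ depend only on $p,q,\psi$. If $\omega>\beta$, then $n<3Rk/\beta$
and $\Sigma\leq Z_n^\psi$, so the claim follows from Corollary
\ref{cor:growth}. Assume $\omega\leq\beta$. The idea is to add up many windows of
these sparse paths, so as to produce one path with a fixed density of nonzero
digits.

\emph{One window.} Choose $N\in\mathcal F$ with probability $W^\psi(N)/\Sigma$.
Extend its path by $K_j=a_j=0$ for $j<0$, and declare these positions inactive.
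The function $f=\log\psi\leq0$ is Lipschitz with $f(0)=0$, and by \eqref{eq:err}
\[
 \log\Sigma=H(N)+\E\sum_{-\infty<j<n}f(e_j).
\]
Let $t$ be uniform in $\{1-L,\dots,n-L\}$ and independent of $N$. Consider the
window $\tilde a=(a_t,\dots,a_{t+L-1})$ and its history
$\mathcal H=(t,(a_j)_{j<t})$, which determines $K_t$. For each fixed $j$, the
position $t+j$ is active with probability at most $\omega$.

Every position lies in at most $L$ of the $n$ windows, and those in $[0,n-L]$ lie
in exactly $L$. Moreover,
$\E\sum_{0\leq j<L}|e_j(\tilde a)-e_{t+j}|\leq C\omega$. By the chain rule,
\begin{equation}\label{eq:one}
 H(\tilde a\mid\mathcal H)+\E\sum_{0\leq j<L}f(e_j(\tilde a))
 \geq\frac Ln\,(\log\Sigma-L\log q)-C\omega .
\end{equation}

\emph{Superposition.} Take $m=\lfloor\beta/\omega\rfloor$ independent copies
$(\tilde a^i,\mathcal H^i)$, so that $\beta/2\leq m\omega\leq\beta$, and let
$\mathcal H^*$ be the collection of their histories. Adding the $m$ paths gives
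integers $N_0,\dots,N_L$ with digits $b=\sum_i\tilde a^i$, which need not lie in
$A$. The integer $N_0$ is determined by $\mathcal H^*$.

If at least two copies are active at step $j$, let $z_j$ be the list of the digits
of the active copies, in the order of their indices. Otherwise let $z_j$ be
empty. The expected length of $z_j$ is at most $(m\omega)^2\leq\beta^2$. Hence
$H(z_j)\leq C\beta^2\log(1/\beta)$ by \eqref{eq:geom}.

From $N_L$ and $(z_j)$ we can recover $b$ backwards. Indeed, either $b_j$ is the
sum of the list $z_j$, or it is the element of $A$ congruent to $pN_{j+1}$. Given
$\mathcal H^*$, we can then recover all the copies forwards, since at each step
we know which ones are active. Therefore
\begin{equation}\label{eq:ent}
 H(N_L\mid\mathcal H^*)\geq mH(\tilde a\mid\mathcal H)-CL\beta^2\log(1/\beta).
\end{equation}

For real numbers $x_i$, comparison with the one of largest modulus gives
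\[
 \Big|f\Big(\sum_ix_i\Big)-\sum_if(x_i)\Big|\leq C\sum_{i\neq i'}|x_i|^{1/2}|x_{i'}|^{1/2}.
\]
Since $\E|e_j(\tilde a)|^{1/2}\leq C\omega$, independence and \eqref{eq:err} yield
\begin{equation}\label{eq:wt}
 \E\log W_L^\psi(N_L)\geq m\,\E\sum_{0\leq j<L}f(e_j(\tilde a))-CL\beta^2 .
\end{equation}

\emph{Conclusion.} The ancestor of $N_L$ of order $L$ differs from $N_0$ by at
most $|e_0(b)|+1$, which has bounded mean. Its entropy given $\mathcal H^*$ is
thus bounded. Conditioning on it and using \eqref{eq:gibbs}, we obtain
\[
 H(N_L\mid\mathcal H^*)+\E\log W_L^\psi(N_L)\leq\log Z_L^\psi+C .
\]
We combine this with \eqref{eq:one}--\eqref{eq:wt} and with $m/n\geq\beta/(6Rk)$:
\[
 \log\Sigma\leq L\log q+6Rk\Big(\frac{\log Z_L^\psi+C}{\beta L}+C\beta\log\frac1\beta\Big).
\]
By Corollary \ref{cor:growth}, $\log Z_L^\psi=o(L)$. Choosing $\beta$ small and
then $L$ large makes the last term at most $\delta k$.
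\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Take a periodic Lipschitz function between $\varphi+\varepsilon$ and
$\varphi+2\varepsilon$, and let $\psi$ be its minimum with $1$. For small
$\varepsilon$ this is a regular weight with $\rho(\psi)<\lambda$, by
\eqref{eq:usc}. We have $\varphi\leq\psi$, and there is $c_0>0$ such that
$\varphi(x)\leq e^{-2c_0}\psi(x)$ whenever $\|x\|\geq1/(4q)$.

Let $N\neq0$ and $|\xi-N|\leq1/2$. We have $a_j=qe_j-pe_{j+1}$, $e_n=0$ and
$|e_j|\leq5/9$. Hence at least $k(N)/2$ indices $j<n$ satisfy
$\|\lambda^{n-j}N\|\geq1/(2q)$. All but boundedly many of them satisfy
$\|\lambda^{n-j}\xi\|\geq1/(4q)$. Thus
\[
 W^\varphi(\xi)\leq Ce^{-c_0k(N)}W^\psi(N).
\]
Put $\delta=c_0/6$, and take $R\geq\max\{2,q/\delta\}$ as in Lemma
\ref{lem:depth}. Give each record the mass $\prod d_j^{-3}$, the product being
over its triples. For fixed $k$, the total mass is at most
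$(1+q\sum_{d\geq R}d^{-3})^k\leq e^{\delta k}$. By Lemma \ref{lem:depth}, each
record that occurs has mass at least $e^{-3\delta k}$. So at most $e^{4\delta k}$
records occur. Only finitely many integers have $n<R$, and Proposition
\ref{prop:amplify} gives
\[
 \int_\R W^\varphi\leq C+C\sum_{k\geq1}e^{(5\delta-c_0)k}<\infty.\qedhere
\]
\end{proof}

\section{The divergent setting}\label{sec:div}
The quantity $\theta\rho$ describes an average over all starting points. We now
show that, when it exceeds one, it is also the growth rate from the starting
point $0$.

\begin{theorem}\label{thm:div}
Let the weight $\varphi$ be a positive power of the modulus of a trigonometric
polynomial, and suppose that $\gamma:=\log(\theta\rho(\varphi))>0$. Then
$\int_{-T}^TW^\varphi=T^{\gamma/\log\theta+o(1)}$ as $T\to\infty$.
\end{theorem}

We can write
\begin{equation}\label{eq:factor}
 \varphi(x)=g(x)\prod_{z\in\mathcal Z}\|x-z\|^{r_z},
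\end{equation}
where $g$ is positive and Lipschitz, $\mathcal Z\subset\R/\Z$ is finite, and
$r_z>0$. Our first lemma turns any suitable distribution of blocks into a lower
bound.

\begin{lemma}\label{lem:realize}
Let $b$ be a random integer with $|b|<q^\ell/2$ that is uniform modulo $p^\ell$
and takes at least two values in each class. Let $b_0,b_1,\dots$ be independent
copies of $b$, choose an integer $K$ with $q^\ell K+b_0\equiv0\pmod{p^\ell}$, and
put
\[
 x_j=\theta^j\Big(K+q^{-\ell}\sum_{i\geq0}b_i\lambda^{i\ell}\Big)\bmod1,\qquad0\leq j<\ell .
\]
These points do not depend on the choice of $K$, and
\[
 \liminf_n\frac1n\log\int_{|\xi|\leq2\theta^{n\ell}}W^\varphi
 \geq H(b\mid b\bmod p^\ell)+\E\sum_{j<\ell}\log\varphi(x_j).
\]
\end{lemma}
\begin{proof}
Put $w(a)=p^\ell\,\Prob(b=a)$. This function sums to one on each class modulo
$p^\ell$, and $w_*:=\max w<1$. Hence it defines a random path
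$0=K_0,K_1,\dots$ for the pair $(p^\ell,q^\ell)$, in which each available digit
$a$ is chosen with probability $w(a)$. Denote its digits by $a_0,a_1,\dots$.

We claim that, for every function $F$ of $i$ consecutive digits,
\begin{equation}\label{eq:lln}
 \frac1n\sum_{t<n}\E F(a_t,\dots,a_{t+i-1})\longrightarrow\E F(b_0,\dots,b_{i-1}).
\end{equation}
Apply Theorem \ref{thm:growth} to $(p^{i\ell},q^{i\ell})$ with the weights
$e^{sF}\prod w$. For small $|s|$, the maximum in that theorem is its second term,
which equals $\E e^{sF(b_0,\dots,b_{i-1})}$. By Jensen's inequality, $s$ times the
expected average of $F$ over consecutive disjoint blocks is asymptotically at
most $\log\E e^{sF(b_0,\dots,b_{i-1})}$, from any starting point. Letting
$s\to0^\pm$ and averaging over the $i$ offsets proves \eqref{eq:lln}.

Let $\xi=K_n+U$, with $U$ independent and uniform in $[0,1]$. Its differential
entropy is $H(K_n)$, so Jensen's inequality gives
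\[
 \log\int_{|\xi'|\leq2\theta^{n\ell}}W^\varphi(\xi')\,d\xi'
 \geq H(K_n)+\sum_{j\geq1}\E\log\varphi(\lambda^j\xi).
\]
By \eqref{eq:lln},
$H(K_n)=-\sum_{t<n}\E\log w(a_t)=nH(b\mid b\bmod p^\ell)+o(n)$. Let
$f=\max\{\log\varphi,-M\}$. The points $x_j$ are continuous functions of the
digits, so \eqref{eq:lln} and \eqref{eq:err} also give
\[
 \frac1n\sum_{j=1}^{n\ell}\E f(\lambda^j\xi)\longrightarrow\E\sum_{j<\ell}f(x_j).
\]

It remains to remove the truncation. Given $K_t$, the variable
$\lambda^{(n-t)\ell}\xi-K_t$ lies in $[-2,2]$. It falls in a prescribed interval
of length $\lambda^{i\ell}$ with probability at most
$C\max\{w_*,\lambda^\ell\}^i$. Indeed, this event confines $K_{\min\{t+i,n\}}$ to
boundedly many values, and if $t+i>n$ it also confines $U$ to an interval of
length $\lambda^{(t+i-n)\ell}$. By \eqref{eq:factor}, the variables
$\log\varphi(\lambda^j\xi)$ are therefore bounded in $L^2$, uniformly in $j$ and
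$n$, and we may let $M\to\infty$. The terms with $j>n\ell$ contribute $O(1)$, by
the same estimate and because $\log\varphi(x)=O(|x|)$ near $0$.
\end{proof}

To keep the points $x_j$ away from the zeros of $\varphi$, we will add a sparse
noise to the digits. The next lemma measures its effect.

\begin{lemma}\label{lem:noise}
Let $D\geq2$ be an integer and $0<\tau\leq1/D$. Let
$\eta=q^{-1}\sum_{i\geq0}v_i\lambda^i$, where the $v_i\in\{0,1\}$ are independent
with mean $\tau$. Put $\Gamma_D=\{0\}\cup\{-\lambda^d/q:0\leq d\leq D\}\subset\R/\Z$.
For all sufficiently small $\varepsilon>0$ and all $x$,
\[
 \E\log^+\frac{\max\{\|x\|,\varepsilon\}}{\|x+\eta\|}
 \leq C\tau D+C\,\mathbf 1\{\dist(x,\Gamma_D)\leq\lambda^D\},
\]
where $C$ depends only on $p$ and $q$.
\end{lemma}
\begin{proof}
Since $\lambda\leq1/10$, an arc of length $\lambda^de^{-s}$ containing $\eta$
fixes the digits up to the index $d+s/\log\theta-O(1)$. Hence, given
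$v_0,\dots,v_d$, the probability of such an arc is at most $Ce^{-c\tau s}$, and
\begin{equation}\label{eq:arc}
 \E\Big[\log^+\frac{\lambda^d}{\|x+\eta\|}\,\Big|\,v_0,\dots,v_d\Big]\leq\frac C\tau .
\end{equation}
If $\|x\|<\varepsilon\leq\lambda^D$, the same tail bound shows that the
expectation in the statement is at most $C\varepsilon^{c\tau}/\tau$. This is at
most $1$ for small $\varepsilon$, and the indicator equals $1$.

Let $\|x\|\geq\varepsilon$, and let $d$ be the first index with $v_d=1$. Each value
of $d$ has probability at most $\tau$, and
$\lambda^d/q\leq\eta\leq2\lambda^d/q$. If $\eta\geq2\|x\|$, the integrand
vanishes. If $\eta\leq\|x\|/2$, it is at most $2\eta/\|x\|$, which contributes
$O(\tau)$ in total. There remain boundedly many values of $d$, all with
$\lambda^d\asymp\|x\|$. By \eqref{eq:arc}, each contributes $O(1)$.

Suppose in addition that $\dist(x,\Gamma_D)>\lambda^D$. Then the remaining values
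satisfy $d<D$ and $\|x+\lambda^d/q\|>\lambda^D$. If $v_i=0$ for $d<i\leq D$, we
get $\|x+\eta\|\geq\lambda^D/2$, which contributes $O(\tau D)$. The other case has
probability at most $\tau^2D$. By \eqref{eq:arc} with $D$ in place of $d$, it
contributes $O(\tau^2D(D+1/\tau))=O(\tau D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Let $\psi^\varepsilon$ be obtained from \eqref{eq:factor} by replacing each
$\|x-z\|$ with $\max\{\|x-z\|,\varepsilon\}$. For small $\varepsilon$ these are
regular weights, and they decrease uniformly to $\varphi$. We have
$\int_{|\xi|\leq\theta^n}W^\varphi\leq C_\varepsilon Z_n^{\psi^\varepsilon}$, so the upper
bound follows from Corollary \ref{cor:growth} and \eqref{eq:usc}.

For the lower bound, fix $\delta\in(0,1)$ and a weight
$\bar\psi=\psi^{\varepsilon_1}$ with $\log(\theta\rho(\bar\psi))<\gamma+\delta$. We
will take a large even $D$, then $\tau=\delta/D$, then
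$\psi=\psi^\varepsilon\leq\bar\psi$ with $\varepsilon$ as in Lemma
\ref{lem:noise}. Finally $\ell\to\infty$ along multiples of $D$.

\emph{Step 1: visits to a small set.} Let $G(N)$ be the number of $0\leq j<\ell$
for which $\lambda^{\ell-j}N$ is within $2\lambda^D$ of $\mathcal Z+\Gamma_D$
modulo one. We claim that, if $D$ is large, then for every $K$
\begin{equation}\label{eq:visits}
 \sum_NW_\ell^{\bar\psi}(N)\,e^{\gamma G(N)}\leq e^{\gamma D}e^{(\gamma+2\delta)\ell},
\end{equation}
where $N$ runs over the descendants of $K$ of order $\ell$.

Cut the path into blocks of length $D/2$, and call a block forced if the previous
one contains an index counted by $G$. Then $G\leq\frac D2(1+\#\{\text{forced
blocks}\})$. If $j$ is counted and $j\leq j'\leq j+D$, then by \eqref{eq:err} the
integer $K_j$ leaves only $O(D)$ possibilities for $K_{j'}$. So, given the earlier
blocks, a forced block has $O(D^2)$ possible values. We sum from the last block to
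the first, using bounded distortion. Each block contributes a factor of at most
$C(Z_{D/2}^{\bar\psi}+D^2e^{\gamma D/2})$, with $C$ independent of $D$. By
Corollary \ref{cor:growth} this is at most $e^{(\gamma+2\delta)D/2}$ for large
$D$, which proves \eqref{eq:visits}.

\emph{Step 2: typical starting points.} Let $u$ be uniform in
$\{0,\dots,p-1\}^\ell$. The class modulo $p^\ell$ from which $u$ can be read
depends bijectively on $u$. Let $N(u)$ be the endpoint reached from a
representative of this class, and put
\[
 Q(u)=\sum_{y\in\Z,\ |y|\leq\theta^\ell/4}W_\ell^\psi(N(u)+y),\qquad
 W_\ell^\psi(N(u)+y)=\prod_{j<\ell}\psi\big(e_j(u)+\lambda^{\ell-j}y\big).
\]
The integers $N(u)+y$ have at most two ancestors of order $\ell$. Hence
$Q\leq(\theta\rho(\psi))^\ell e^{o(\ell)}$ by Corollary \ref{cor:growth}.

Each class modulo $q^{\ell-1}$ contains an $N$ for which the fractional part of
$\lambda^\ell N$ is less than $1/q$. Since $0\leq e_0(u)\leq1/9$, this $N$ is
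congruent modulo $q^\ell$ to some $N(u)+y$ as above. Moreover
$W_\ell^\psi\geq(\min\psi)W_{\ell-1}^\psi$, so \eqref{eq:regular} gives
$\E Q\geq(\theta\rho(\psi))^\ell e^{-o(\ell)}$.

It follows that $Q\geq\frac12\E Q$ with probability at least $e^{-o(\ell)}$.
Changing one coordinate of $u$ changes $\log Q$ by a bounded amount. By
McDiarmid's inequality and $\rho(\psi)\geq\rho(\varphi)$, we conclude that
\begin{equation}\label{eq:typical}
 \E\log Q\geq\gamma\ell-o(\ell).
\end{equation}

Given $u$, choose $y$ with probability $W_\ell^\psi(N(u)+y)/Q(u)$, and put
$N=N(u)+y$. Then
\begin{equation}\label{eq:value}
 H(y\mid u)+\E\log W_\ell^\psi(N)=\E\log Q .
\end{equation}
Jensen's inequality and \eqref{eq:visits} give
$\gamma\,\E[G(N)\mid u]\leq(\gamma+2\delta)\ell-\log Q(u)+O(1)$. Hence, by
\eqref{eq:typical},
\begin{equation}\label{eq:fewvisits}
 \E G(N)\leq2\delta\ell/\gamma+o(\ell).
\end{equation}

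\emph{Step 3: adding noise.} Let $v\in\{0,1\}^\ell$ be independent of $(u,y)$, with
independent coordinates of mean $\tau$. Define
\[
 b=\sum_{j<\ell}(u_j+v_j)p^jq^{\ell-1-j}+p^\ell y .
\]
Then $|b|\leq(\frac19+\frac14)q^\ell$. The residue of $b$ modulo $p^\ell$ is uniform
and depends only on $(u,v)$, and every $y$ has positive probability. So Lemma
\ref{lem:realize} applies, and $H(b\mid b\bmod p^\ell)\geq H(y\mid u)$.

Build each $b_i$ from an independent copy of $(u,y,v)$. The points of Lemma
\ref{lem:realize} then take the form
\[
 x_j=\lambda^{\ell-j}N+\zeta_j+\eta_j\pmod1 .
\]
Here $N$ comes from $b_0$. The term $\zeta_j$ comes from the variables $(u,y)$ of
the later blocks and satisfies $|\zeta_j|\leq\lambda^{\ell-j}$. The term $\eta_j$
collects the noise of all blocks from position $j$ onwards. It is independent of
$(N,\zeta_j)$ and has the law of $\eta$.

We apply Lemma \ref{lem:noise} at each zero in \eqref{eq:factor}, and use
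$\E\eta\leq\tau$ for the factor $g$. For $j\leq\ell-D$, the indicator in that
lemma vanishes unless $j$ is counted by $G(N)$. Removing the terms $\zeta_j$
changes $\sum_j\log\psi$ by $O(1)$. Therefore
\[
 \E\sum_{j<\ell}\log\varphi(x_j)\geq\E\log W_\ell^\psi(N)-C\delta\ell-C\,\E G(N)-O(1),
\]
where $C$ depends only on $p,q,\varphi$.

By \eqref{eq:typical}--\eqref{eq:fewvisits}, the lower bound of Lemma
\ref{lem:realize} is at least $(\gamma-C\delta)\ell$ for large $\ell$. The integral
is monotone in $T$ and $\delta$ is arbitrary, so the proof is complete.
\end{proof}

\section{Bernoulli convolutions}\label{sec:bern}
We conclude with the unbiased Bernoulli convolution $\nu_\lambda$, for which
$|\chi(t)|=|\cos\pi t|$. By positivity, $\rho(\varphi)$ lies between the minimum
and the maximum of $\Lop_\varphi1$. These two bounds already locate the threshold
very precisely.

\begin{corollary}\label{cor:bern}
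Let $\lambda=p/q$ be as in \eqref{eq:series}.
\begin{enumerate}
\item If $p\sin\frac\pi{2q}>1$ or $\lambda=2/3$, then $\widehat\nu_\lambda\in L^1(\R)$,
and so $\nu_\lambda$ has a continuous density. This covers all
$\lambda\geq2/\pi+q^{-2}$ and all rational $\lambda\in[0.64,1)$.
\item If $p\tan\frac\pi{2q}<1$, then $\widehat\nu_\lambda\notin L^1(\R)$. This
covers all $\lambda\leq2/\pi-q^{-2}$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $0\leq y\leq1/q$ we have
$\sum_{a=0}^{q-1}\sin\pi(y+a/q)=\cos\pi(y-\frac1{2q})/\sin\frac\pi{2q}$. Hence,
using $q\geq3$ for the outer inequalities,
\[
 \frac2\pi-\frac\pi{4q^2}\leq\frac1{q\tan\frac\pi{2q}}\leq\rho(1)
 \leq\frac1{q\sin\frac\pi{2q}}\leq\frac2\pi+\frac\pi{10q^2}.
\]
Theorem \ref{thm:main} gives both trigonometric criteria.

For $\lambda=2/3$, write $\Lop=\Lop_{|\chi|}$. We have $\Lop1(x)\leq2/3$, with
equality only if $2x\in\Z$. For such an $x$, the points $\lambda x+a/3$ are three
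consecutive multiples of $1/3$. The weight is positive at all of them, and only
one lies in $\frac12\Z$. Thus $\Lop^21<4/9$ everywhere, and $\rho(1)<2/3$.

Finally, $2/\pi+\pi/(10q^2)$ is less than $2/3$ for $q\geq4$ and less than $0.64$
for $q\geq10$, and no fraction in $[0.64,2/3)$ has $q\leq9$.
\end{proof}

\begin{example}
We have $9\sin(\pi/28)>1$ and $5\tan(\pi/16)<1$. So the Fourier transform is
integrable for $\lambda=9/14$ and is not integrable for $\lambda=5/8$, although by
\cite{CFMZ} both measures have densities in every $L^s$ with $s<\infty$.
\end{example}

\begin{example}
If $k<q$ is a positive integer and $\varphi(t)=\cos^{2k}\pi t$, then
$\Lop_\varphi1$ is constant, and $\rho(2k)=4^{-k}\binom{2k}k$. For $\lambda=2/5$ we
get $\rho(4)=3/8<\lambda<1/2=\rho(2)$. Hence $2<r_*<4$. In particular, the
convolution square of the singular measure $\nu_{2/5}$ has a square-integrable
density.
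\end{example}

\begin{remark}
Theorem \ref{thm:main} does not decide the endpoint $r=r_*$. Nor does it decide
whether the density of $\nu_\lambda$ is continuous for the ratios $\lambda>1/2$
in the second part of Corollary \ref{cor:bern}. It shows that, for these ratios,
continuity cannot come from absolute convergence of the Fourier integral.
\end{remark}

\appendix
\section{Technical results from number theory and probability}\label{app}

The following consequence of the $p$-adic Subspace Theorem is the only
Diophantine input. We state it over the rationals.

\begin{theorem}[Theorem 2 of \cite{Ev}]\label{thm:evertse}
Let $S$ be a finite set of primes, $\varpi\in S$, $M\geq1$ and $\varepsilon>0$.
Denote by $[x]_S$ the largest divisor of $x$ with no prime factor in $S$. There is
$c>0$ such that all integers $x_1,\dots,x_i$, with $i\leq M$ and with no vanishing
nonempty subsum, satisfy
\[
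 |x_1+\dots+x_i|_\varpi\,\prod_{j}[x_j]_S\geq
 c\,\max_j|x_j|_\varpi\,\big(\max_j|x_j|\big)^{-\varepsilon}.
\]
\end{theorem}

\begin{theorem}[McDiarmid's inequality \cite{McD}]
Let $F$ be a function of $\ell$ independent random variables that changes by at
most $C$ when one variable is changed. Then
$\Prob(F\geq\E F+t)\leq\exp(-2t^2/(C^2\ell))$ for all $t\geq0$.
\end{theorem}

We also use three standard facts on entropy, for which we refer to \cite{CT}. For
a random variable $X$ with values in a finite set and a positive function $w$ on
that set,
\begin{equation}\label{eq:gibbs}
 H(X)+\E\log w(X)\leq\log\sum_xw(x).
\end{equation}
For a random nonnegative integer $X$ with mean at most $s$,
\begin{equation}\label{eq:geom}
 H(X)\leq(1+s)\log(1+s)-s\log s .
\end{equation}
By Pinsker's inequality, the total variation distance between the law of $(X,Y)$
and the product of its marginals is at most $\sqrt{I(X;Y)/2}$.

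Finally, Bauer's maximum principle states that an upper semicontinuous affine
function on a nonempty compact convex subset of a locally convex space attains
its maximum at an extreme point. The extreme invariant measures of the shift are
the ergodic ones.

\end{document}
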